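\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}

\begin{document}

\title[Decomposable Form Equations]{A Bound for the Number of Solutions of Decomposable Form Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

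Let $K$ be a number field, and let $S$ be a set of $s<\infty$ places of $K$
containing the infinite ones. Let $\cO_S$ be the ring of $S$-integers. A form
$F\in\cO_S[X_1,\ldots,X_m]$ of degree $d$ in $m\geq 2$ variables is
\emph{decomposable} if it is a product of $d$ linear forms over $\Qbar$.
The associated \emph{decomposable form equation} is
\begin{equation}\label{eqn:F}
F(x)\in\cO_S^*,\qquad x\in\cO_S^m .
\end{equation}
Let $N(F,S)$ be the number of its solutions up to multiplication by $\cO_S^*$.

Thue--Mahler equations, norm form equations and resultant equations are all of
this type. Criteria for the finiteness of $N(F,S)$ go back to Schmidt \cite{Sch1}
and Evertse and Gy\H{o}ry \cite{Eve-Gyo1}. The first bounds independent of the
coefficients of $F$ are due to Evertse \cite{Eve1} for binary forms and to Schmidt
\cite{Sch2} for norm forms. The best general bound known to us was proved by
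Evertse \cite{Eve2} in 1995: if $N(F,S)$ is finite, then
\begin{equation}\label{eqn:Evertse}
N(F,S)\leq (2^{33}d^2)^{m^3s}.
\end{equation}
A bound of the same shape holds for the number of families of solutions when
$N(F,S)$ is infinite \cite{Eve-Gyo2}. For irreducible binary forms of degree
$d\geq3$, work of Bombieri and Schmidt \cite{Bom-Sch} and Bombieri \cite{Bom} led to
Evertse's bound $(5\cdot10^6d)^s$ in \cite{Eve3}. The history is described in
\cite{EGS}.

Each of these bounds loses a power of $d$ for every place of $S$, because at every
place a solution may be close to any of the $d$ hyperplanes on which $F$ vanishes.
We settle the problem of whether this loss is necessary. For every $m$, the degree
can be removed from the base of the exponential.

Call a subspace $W\subset K^m$ \emph{full} if $F|_W\neq0$ and the linear factors of
$F|_W$, taken up to proportionality, form a basis of the dual of $W\otimes\Qbar$.
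On such a subspace $F$ is a constant times a product of powers of full norm forms,
and (\ref{eqn:F}) is governed by Dirichlet's unit theorem. The line through a
solution is full.

\begin{Theorem}[arbitrary forms]\label{thm:all}
There is an absolute constant $C$ such that
$$
N(F,S)\leq d^{\,m(m+1)}\,(2m)^{Cm^2s}
$$
whenever $N(F,S)$ is finite. If the linear factors of $F$ have rank $m$, then,
whether $N(F,S)$ is finite or not, the solutions of (\ref{eqn:F}) lie in at most
that many full subspaces.
\end{Theorem}

A large degree in fact helps, unless many of the hyperplanes pass through one
point. Let $\theta(F)$ be the largest proportion of the $d$ linear factors of $F$
that vanish at a common point of $\bP^{m-1}(\Qbar)$.

\begin{Theorem}[forms with few factors through each point]\label{thm:one}
Let $\kappa=(m+2)^{-2}$. There is a constant $C$, depending only on $m$, such that
if $\theta(F)<1/2$, then
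$$
N(F,S)\leq d^{\,C(1+s\,\theta(F)^{\kappa})}.
$$
\end{Theorem}

If any $m$ of the factors are independent and $d>2m-2$, then $\theta(F)=(m-1)/d$,
and Theorem \ref{thm:one} gives
$$
N(F,S)\leq d^{\,C}\Bigl(1+C\,\frac{\log d}{d^{\kappa}}\Bigr)^{s}
$$
with a new $C=C(m)$. So the base tends to $1$ as the degree grows, uniformly in
$K$, $S$ and $F$. This applies to the equation $\mathrm{Res}(f,g)\in\cO_S^*$, where
$f$ is a given squarefree binary form of degree $d$ and $g$ is an unknown binary
form of degree $m-1$. The base also tends to $1$ for norm forms of extensions
without intermediate fields (Corollary \ref{cor:norm}). We have not optimized the
exponents. For fixed $d$, no bound polynomial in $s$ is possible \cite{EST}, and
our method does not give a subexponential one.

Both theorems use the quantitative Subspace Theorem of Evertse and Ferretti
\cite{Eve-Fer2}, which requires a choice of linear forms at each place. As in
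\cite{Sch2, Eve2}, we cover the solutions by proper subspaces and use induction on
the dimension. The new point in Theorem \ref{thm:all} is that we do not look for the
closest hyperplanes place by place. We extend each place of $K$ to the splitting
field once and for all, and draw the forms at every place from one set of fewer than
$2m$ factors. An average over the Galois group shows that some conjugate of this set
is good enough.

For Theorem \ref{thm:one} we prescribe the behavior of a solution at only a small
proportion of the places. If the solution comes very close to some of the
hyperplanes, this is enough for the Subspace Theorem. Stewart \cite{Ste} made a
related saving for Thue equations, by using only a divisor of the right-hand side.
The remaining solutions are treated by a finite equidistribution statement
(Proposition \ref{pro:equi}), in the spirit of the theorems of Szpiro, Ullmo and
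Zhang \cite{SUZ} and Yuan \cite{Yua}. We prove it by writing a quotient of two
interpolation determinants, which does not depend on the choice of a basis, in many
bases, and comparing the local contributions. Interpolation determinants are used to
count points in \cite{Bom-Pil}, and bases of monomials in given forms are used in
\cite{Cor-Zan, Eve-Fer1}.

Section \ref{sec:Setting} fixes notation and states two covering propositions.
Section \ref{sec:Derive} derives the theorems from them. Section \ref{sec:Tools}
recalls the Diophantine results that we need. Section \ref{sec:ProofA} proves the
first proposition. Section \ref{sec:Objects} introduces the objects used for the
second, which is proved in Section \ref{sec:ProofB}.

\section{The Setting}\label{sec:Setting}

\subsection{Places and heights}
For a place $v$ of $K$ above $p\leq\infty$, let $|\cdot|_v$ be the absolute value
which restricts to $|\cdot|_p^{[K_v:\bQ_p]/[K:\bQ]}$ on $\bQ$. Let $E/K$ be a finite
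Galois extension with group $G$. We fix one extension of each $|\cdot|_v$ to $E$.
The letter $v$ always denotes a place of $K$. Put $\eps_v=[K_v:\bR]/[K:\bQ]$ if $v$
is infinite and $\eps_v=0$ otherwise. Then
$$
\sum_v\eps_v=1,\qquad |a_1+\cdots+a_k|_v\leq k^{\eps_v}\max_i|a_i|_v,\qquad
[K:\bQ]\leq 2s.
$$
We write $\avg$ for the uniform average over a finite set. For $a\in E^*$ and
$y\in\bP^k(E)$, the product formula and the absolute logarithmic height take the form
\begin{equation}\label{eqn:product}
\sum_v\avg_{\tau\in G}\log|\tau a|_v=0,\qquad
h(y)=\sum_v\avg_{\tau\in G}\log\max_i|\tau y_i|_v .
\end{equation}
In particular $\sum_v\avg_\tau\bigl|\log|\tau a|_v\bigr|=2h(a)$.

\subsection{Systems and unit points}
\begin{df}
A \emph{system} on a $K$-vector space $V$ of dimension $n$ is a family
$\cL=(L_1,\ldots,L_d)$ of nonzero linear forms on $V\otimes E$ which span the dual
space and are permuted by $G$, with multiplicities. A \emph{unit point} is a vector
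$x\in V$ such that every $L_i(x)$ is a unit at all places of $E$ not above $S$.
\end{df}

For each $\tau\in G$ we choose a permutation $i\mapsto\tau i$ with
$\tau L_i=L_{\tau i}$. If $x_0$ is a unit point, the forms $L_i/L_i(x_0)$ are a system
with the same unit points. We say that it is \emph{normalized at} $x_0$. A system
restricts to a system on any subspace that contains a unit point. Full subspaces are
defined by means of the form $L_1\cdots L_d$.

For a unit point $x$, put
$$
u_{v,i}(x)=\log|L_i(x)|_v .
$$
This vanishes for $v\notin S$. A \emph{basis} $I$ will mean an $n$-tuple of indices
whose forms are independent. We compute $\det L_I$ in fixed coordinates on $V$, and put
$$
h(\cL)=\sum_v\log\max_I|\det L_I|_v .
$$
Since $G$ permutes the forms, $h(\cL)$ is the height of the vector of all the
determinants, and $\sum_v\max_iu_{v,i}(x)$ is the height of $(L_1(x):\cdots:L_d(x))$.
If $x_1,\ldots,x_n$ are independent unit points, then expanding
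$\det L_I\cdot\det(x_1,\ldots,x_n)=\det(L_i(x_j))$ gives
\begin{equation}\label{eqn:hL}
h(\cL)\leq\sum_{j=1}^n\sum_v\max_iu_{v,i}(x_j)+\log n! .
\end{equation}

\begin{lemma}\label{lem:gauss}
Suppose that the factors of $F$ have rank $m$ and that $x_0$ solves (\ref{eqn:F}).
Write $F=F(x_0)L_1\cdots L_d$ over a Galois extension $E$, with $L_i(x_0)=1$. Then
the $L_i$ form a system on $K^m$, and every solution is a unit point. Two proportional
solutions differ by a factor in $\cO_S^*$.
\end{lemma}
\begin{proof}
By unique factorization $G$ permutes the $L_i$. Let $w$ be a place of $E$ not above
$S$, and let $|L_i|_w$ be the largest absolute value of a coefficient. For a solution
$x$, Gauss's lemma gives $1=\prod_i|L_i(x)|_w\leq\prod_i|L_i|_w\leq1$. Hence
$|L_i(x)|_w=|L_i|_w=|L_i(x_0)|_w=1$. The last claim follows from $F(ax)=a^dF(x)$.
\end{proof}

\subsection{Connected sets}\label{sec:connected}
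A set $Z$ of nonzero vectors in a space $U$ of dimension $n$ is \emph{connected} if it
spans $U$ and is not contained in $U_1\cup U_2$ for any decomposition $U=U_1\oplus U_2$
into nonzero subspaces. We use the following standard facts about the components of a
matroid.

Choose any basis of $U$ in a spanning set $Z$, and join each other element of $Z$ to the
basis vectors that occur in its expansion. Then $Z$ is connected if and only if this
bipartite graph is connected. In that case the basis and at most $n-1$ other elements
already give a connected graph. Finally, a finite spanning set $Z$ determines a unique
decomposition $U=\bigoplus U_k$ such that $Z\subset\bigcup U_k$ and each $Z\cap U_k$ is
connected in $U_k$.

\subsection{Two covering propositions}
Theorem \ref{thm:all} will follow from the first of these propositions, and Theorem
\ref{thm:one} from the second.

\begin{proposition}[covering by subspaces]\label{pro:A}
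Suppose that $n\geq2$ and that the forms of a system on $V$ are a connected set. Then
the unit points lie in at most $d^{2n}(2n)^{Cns}$ proper subspaces of $V$, where $C$
is absolute.
\end{proposition}

\begin{proposition}[covering by hypersurfaces]\label{pro:B}
There are $\theta_0>0$ and $C$, depending only on $m$, with the following property.
Take a system on $K^m$ such that at most $b$ of its forms vanish at any point of
$\bP^{m-1}(\Qbar)$, where $\theta=b/d\leq\theta_0$. Let $Y\subset\bP^{m-1}_K$ be an
integral closed subscheme of positive dimension. Then the unit points on $Y$ lie on at
most $d^{\,C(1+s\theta^\kappa)}$ hypersurfaces over $K$, of degree at most $2d$, none
of which contains $Y$.
\end{proposition}

\section{From coverings to the number of solutions}\label{sec:Derive}

In this section we assume Propositions \ref{pro:A} and \ref{pro:B}. The value of $C$
may change from one occurrence to the next.

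\subsection{Full subspaces}
\begin{lemma}\label{lem:full}
The unit points of a system on a space $V$ of dimension $m$ lie in at most
$d^{\,m(m+1)}(2m)^{Cm^2s}$ full subspaces, with $C$ absolute. If fewer than $d/2$ of
the forms vanish at each nonzero vector of $V\otimes\Qbar$, these subspaces are lines.
\end{lemma}
\begin{proof}
Suppose that $V$ is not full. Then, in the decomposition of the dual space determined
by the forms, some summand $U$ has dimension $n\geq2$. The group $G$ permutes the
summands. So $U$ is defined over the fixed field $K'$ of its stabilizer, and
$[K':K]\leq m/n$. The forms in $U$ are a connected system on an $n$-dimensional quotient
$V'$ of $V\otimes K'$. Unit points of $V$ map to unit points of $V'$ with respect to the
places above $S$, and there are at most $ms/n$ such places. The image of $V$ spans
$V'$, so a proper subspace of $V'$ has a proper preimage in $V$.

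By Proposition \ref{pro:A}, the unit points therefore lie in at most
$d^{2m}(2m)^{Cms}$ proper subspaces of $V$. Discard those without unit points, and
repeat the argument on those which are not full. A line through a unit point is full,
so the first claim follows from $\sum_{n=2}^m2n\leq m(m+1)$.

On a full subspace of dimension $k\geq2$, the forms fall into $k$ independent classes
of proportional forms. All classes but a smallest one vanish at a common nonzero vector,
and they contain at least $d/2$ forms. This proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:all}}
We may assume that there is a solution. The second assertion follows from Lemmas
\ref{lem:gauss} and \ref{lem:full}. Suppose that $N(F,S)$ is finite. Then the factors
have rank $m$, since otherwise we could translate a solution by the integral vectors in
their common kernel. It remains to count the solutions in one full subspace $W$.

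Normalize at a solution in $W$, and let $\ell_1,\ldots,\ell_k$ be the distinct
restrictions of the forms to $W$. They are a basis of the dual space and are permuted by
$G$. So $x\mapsto(\ell_1(x),\ldots,\ell_k(x))$ identifies $W$ with an \'etale
$K$-subalgebra of $E^k$. The solutions in $W$ are exactly the $S$-units of this algebra
that lie in the lattice $\Lambda=W\cap\cO_S^m$. As $1\in\Lambda$, this lattice contains
its ring of multipliers. That ring is an $\cO_S$-order, and its units have finite index
in the group of all $S$-units of the algebra. Hence the latter group is finite modulo
$\cO_S^*$.

It follows that each $\ell_j(x)/\ell_1(x)$ is a root of unity. It lies in a fixed field
of degree at most $m^2[K:\bQ]\leq2m^2s$, and a field of degree $f$ has at most $2f^2$
roots of unity. So $W$ contains at most $(8m^4s^2)^m\leq(2m)^{Cms}$ classes of
solutions. This proves Theorem \ref{thm:all}.

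\subsection{Proof of Theorem \ref{thm:one}}
Since $\theta(F)<1/2$, the factors have rank $m$, and $N(F,S)$ is finite by Lemmas
\ref{lem:gauss} and \ref{lem:full}. If $\theta(F)>\theta_0$, the bound follows from
Theorem \ref{thm:all}.

Otherwise start with the list consisting of $\bP^{m-1}_K$. Replace each member $Y$ of
positive dimension by the irreducible components of its intersections with the
hypersurfaces of Proposition \ref{pro:B}. The new list still covers the solutions. By
B\'ezout's theorem, the sum of the degrees grows by a factor of at most
$2d\cdot d^{\,C(1+s\theta(F)^\kappa)}$. After $m-1$ steps only closed points remain.
This proves Theorem \ref{thm:one}.

\subsection{Norm forms}
\begin{corollary}\label{cor:norm}
Let $M/K$ be an extension of degree $d>m$ with no proper intermediate field, for instance
one of prime degree. Let $\alpha_1,\ldots,\alpha_m\in M$ be integral over $\cO_S$ and
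independent over $K$, and let $F=N_{M/K}(\alpha_1X_1+\cdots+\alpha_mX_m)$. Then
$$
N(F,S)\leq d^{\,C(1+s\,d^{-\kappa'})},\qquad \kappa'=2^{2-m}\kappa,\quad C=C(m).
$$
\end{corollary}
\begin{proof}
The factors have rank $m$, and the Galois group permutes them primitively. They are
pairwise non-proportional, because $\alpha_2/\alpha_1$ generates $M$. Let $p_j$ be the
largest proportion of them lying in a subspace of dimension $j$, so that $p_1=1/d$. We
claim that $p_{j+1}\leq2\sqrt{p_j}$ for $j+1<m$.

Suppose that a subspace $U$ of dimension $j+1$ contains a proportion $p>2\sqrt{p_j}$.
Two distinct conjugates of $U$ share a proportion at most $p_j$. If there were
$q=\lceil2/p\rceil$ distinct conjugates, their union would contain a proportion at least
$qp-\binom q2p_j>2-\frac34$, which is absurd. So there are fewer than $2/p$. Since
$2p_j/p<p$, some factor lies in $U$ and in no other conjugate. By transitivity every
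factor lies in exactly one conjugate. This gives blocks of size $pd$ with $1<pd<d$,
contrary to primitivity.

The claim gives $\theta(F)=p_{m-1}\leq4d^{-2^{2-m}}$, and Theorem \ref{thm:one} applies
once $d$ exceeds a bound depending on $m$. For smaller $d$, note that a full subspace
containing a solution is a multiple of a subfield of $M$, by the description in the
previous proof of Theorem \ref{thm:all}. It is therefore a line, and Theorem
\ref{thm:all} gives the bound.
\end{proof}

\section{The Subspace Theorem and points of small height}\label{sec:Tools}

\subsection{Two known results}
For a place $w$ of $E$, let $\|\cdot\|_w$ be normalized relative to $E$ as $|\cdot|_v$
was relative to $K$.

\begin{theorem}[Evertse--Ferretti {\cite[Theorem 2.1]{Eve-Fer2}}]\label{thm:EF}
Take a set of at most $R$ linear forms over $E$ in $n\geq2$ variables, and let $H$ be the
multiplicative height of the vector of their $n\times n$ determinants. For each place $w$
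of $E$ choose independent forms $M_{1w},\ldots,M_{nw}$ from this set, and put
$\Delta=\prod_w\|\det(M_{1w},\ldots,M_{nw})\|_w$. Let $c_{iw}$ be real numbers, almost
all zero, with $\sum_ic_{iw}=0$ for each $w$ and $\sum_w\max_ic_{iw}\leq1$. Let
$0<\delta\leq1$. Then the vectors $x\in E^n$ which satisfy
$$
\prod_w\max_i\bigl(\|M_{iw}(x)\|_w\,Q^{-c_{iw}}\bigr)\leq\Delta^{1/n}Q^{-\delta}
$$
for some $Q\geq\max(H^{1/R},n^{1/\delta})$ lie in at most
$$
10^6\,2^{2n}n^{10}\delta^{-3}\log(3R/\delta)\log(\delta^{-1}\log3R)
$$
proper subspaces.
\end{theorem}

The second result is the case of a hyperplane in the uniform Bogomolov theorem for tori.

\begin{theorem}[Bombieri--Zannier \cite{Bom-Zan}, Schmidt \cite{Sch3}]\label{thm:BZ}
For every $l$ there are $c_l,C_l>0$ such that, for all $a_1,\ldots,a_l\in\Qbar^*$, the
equation $a_1y_1+\cdots+a_ly_l=1$ has at most $C_l$ solutions $y\in(\Qbar^*)^l$ which
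have no vanishing subsum and satisfy $h(1:y_1:\cdots:y_l)\leq c_l$.
\end{theorem}

\subsection{Boxes indexed by the places of $K$}
Take a system on $V$ with $n\geq2$. Fix a subset $T\subset S$ with $t$ elements and a
basis $I_v$ for every place $v$ of $K$. Put $\Delta=\prod_v|\det L_{I_v}|_v$. For a unit
point $x$ define
\begin{align*}
\gamma(x)&=\log\Delta-\sum_{v\in T}\sum_{i\in I_v}u_{v,i}(x)
 -n\sum_{v\notin T}\max_{i\in I_v}u_{v,i}(x),\\
e(x)&=\sum_{v\in T}\Bigl(\max_{i\in I_v}u_{v,i}(x)-\min_{i\in I_v}u_{v,i}(x)\Bigr).
\end{align*}
Thus $x$ lies in an adelic box of volume $\exp(-\gamma(x))$, and $e(x)$ measures how far
this box is from a cube.

\begin{lemma}\label{lem:box}
Let $0<\delta\leq1$ and $R\geq d$. With an absolute constant $C$:
\begin{enumerate}
\item[(a)] The unit points with $\gamma(x)\geq\max\{\delta e(x),\,2n\log n,\,h(\cL)/R\}$
lie in at most $(2n/\delta)^{Cn(t+1)}(\log3R)^2$ proper subspaces of $V$.
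\item[(b)] The unit points with $\delta e(x)\leq\gamma(x)<2n\log n$ lie in at most
$(2n/\delta)^{Cns}$ proper subspaces of $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the set of real arrays $(a_{iv})_{v\in T,\,i\in I_v}$ with
$\sum_ia_{iv}=0$ for each $v$ and $\sum_v\max_ia_{iv}\leq1$. For the norm
$\sum_v\max_i|a_{iv}|$ it lies in the ball of radius $n$. By comparing volumes, it has a
$\delta/(2n)$-net consisting of at most $(5n^2/\delta)^{nt}$ of its own elements.

Given $x$ as in (a) or (b), define $Q$ by $\delta\log Q=\max\{\gamma(x),2n\log n\}$.
Since $e(x)\leq\log Q$, the array
$$
\bigl(u_{v,i}(x)-\avg_{j\in I_v}u_{v,j}(x)\bigr)/\log Q
$$
lies in $\mathcal A$. Let $(c_{iv})$ be a point of the net within $\delta/(2n)$ of it, and
put $c_{iv}=0$ for $v\notin T$. With $N_v(x)=\max_{i\in I_v}|L_i(x)|_vQ^{-c_{iv}}$, we get
\begin{equation}\label{eqn:twisted}
\sum_v\log N_v(x)\leq\frac{\log\Delta-\gamma(x)}{n}+\frac{\delta}{2n}\log Q .
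\end{equation}
We treat each point of the net separately.

In case (a), (\ref{eqn:twisted}) reads $\prod_vN_v(x)\leq\Delta^{1/n}Q^{-\delta/(2n)}$.
For each place $w$ of $E$ above $v$ there is $\tau_w\in G$ with
$\|a\|_w=|\tau_wa|_v^{d_w}$, where $d_w=[E_w:K_v]/[E:K]$ and $\sum_{w|v}d_w=1$. At $w$
take the forms $\tau_w^{-1}L_i$ for $i\in I_v$, and the weights $d_wc_{iv}$. Since $x$ is
rational over $K$, we have $\|(\tau_w^{-1}L_i)(x)\|_w=|L_i(x)|_v^{d_w}$. So our
inequality is that of Theorem \ref{thm:EF}, with the same $\Delta$ and with $\delta/(2n)$
in place of $\delta$. The lower bounds for $Q$ hold by assumption. A proper subspace of
$V\otimes E$ meets $V$ in a proper subspace, so (a) follows.

In case (b), $Q$ is independent of $x$, and (\ref{eqn:twisted}) gives
$\prod_vN_v(x)\leq n\Delta^{1/n}$. For infinite $v$, the function $N_v^{1/\eps_v}$ is a
norm on the real vector space $V\otimes K_v$. Partition its unit sphere into at most
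$(9n^4)^{n[K_v:\bR]}$ sets of diameter at most $\rho=1/(2n^4)$. This divides our points
into at most $(9n^4)^{2ns}$ classes according to their directions. Let $x_1,\ldots,x_n$ be
in one class. At the infinite places, scale them to unit vectors and subtract the first
from the others. We obtain, for every $v$,
$$
|\det L_{I_v}|_v\,|\det(x_1,\ldots,x_n)|_v\leq(n!\,\rho^{n-1})^{\eps_v}\prod_jN_v(x_j).
$$
Since $n!\,\rho^{n-1}n^n<1$, the product formula forces $\det(x_1,\ldots,x_n)=0$. So each
class lies in a proper subspace.
\end{proof}

\section{Proof of Proposition \ref{pro:A}}\label{sec:ProofA}

In this section the constants $C$ are absolute.

\subsection{A height for unit points}
Choose a basis $I_0$, and a set $J\supset I_0$ of at most $2n-1$ indices for which the graph
of Section \ref{sec:connected} is connected. We may assume that $1\in I_0$. Discard all
forms that are not conjugate to one of the $L_i$, $i\in J$. This leaves a system and can
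only enlarge the set of unit points. For a unit point $x$ put
$$
p_I(x)=\frac{\det L_I}{\prod_{i\in I}L_i(x)},\qquad \eta(x)=h\bigl((p_I(x))_I\bigr),
$$
where $I$ runs over the bases contained in $J$. These quantities do not depend on the
normalization. By Northcott's theorem $\eta$ takes finitely many values below any bound.
We may assume that a unit point exists. Choose one, $x_0$, with $\eta(x_0)$ minimal, and
normalize at $x_0$.

Let $j\in J\setminus I_0$, and write $L_j=\sum_{i\in I_0}a_{ji}L_i$. If $a_{ji}\neq0$, then
$\pm a_{ji}L_i(x)/L_j(x)$ is a quotient of two of the $p_I(x)$. Applying this to $x$ and to
$x_0$ gives
$$
h\bigl(L_i(x)/L_j(x)\bigr)\leq\eta(x)+\eta(x_0)\leq2\eta(x).
$$
For $\tau\in G$ put
$$
e_\tau(x)=\sum_v\Bigl(\max_{i\in J}u_{v,\tau i}(x)-\min_{i\in J}u_{v,\tau i}(x)\Bigr).
$$
Summing over the at most $2n-2$ edges of a spanning tree of the graph, we find
\begin{equation}\label{eqn:range}
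h\bigl((L_i(x))_{i\in J}\bigr)\leq\avg_{\tau\in G}e_\tau(x)\leq8n\,\eta(x).
\end{equation}

\subsection{The height of the system}
\begin{lemma}\label{lem:system}
Outside two proper subspaces, every unit point satisfies
$$
h(\cL)\leq Cn^4d\,(\eta(x)+1).
$$
\end{lemma}
\begin{proof}
A set which is not connected lies in two proper subspaces. So we may assume that the set of
all unit points is connected. It has a finite connected subset, so there is a least $H$ for
which $\Omega=\{x:\eta(x)\leq H\}$ is connected. The points with $\eta(x)<H$ lie in two proper
subspaces. It suffices to prove that $h(\cL)\leq Cn^4d(H+1)$.

Choose a basis $x_1,\ldots,x_n$ of $V$ in $\Omega$ with $x_1=x_0$. Let
$x'=\sum b_jx_j\in\Omega$, with $b_j\in K$. For $x\in\Omega$ the vector
$z(x)=(L_i(x)/L_1(x))_{i\in I_0}$ has height at most $8nH$ by (\ref{eqn:range}), and
$$
z(x')=\sum_jq_j\,z(x_j),\qquad q_j=b_jL_1(x_j)/L_1(x').
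$$
Cramer's rule gives $h(q_j)\leq Cn^2(H+1)$. Fix $\tau\in G$ and put
$\xi(x)=L_1(x)/L_{\tau1}(x)$. If $b_j\neq0$, then $q_j/\tau q_j=\xi(x_j)/\xi(x')$, because
$b_j\in K$. Now $\xi(x_0)=1$, and each $x_j$ is joined to $x_0$ by a path of length at most
$2n$ in the graph of $\Omega$. Hence $h(\xi(x_j))\leq Cn^3(H+1)$.

Every form is conjugate to one indexed by $J$. Together with (\ref{eqn:range}), this gives
$h(L_i(x_j)/L_1(x_j))\leq Cn^3(H+1)$ for all $i$ and $j$. Now apply (\ref{eqn:hL}).
\end{proof}

\subsection{Average over the conjugates of $J$}
Put
$$
\gamma_\tau(x)=\sum_v\log\max_I|\tau p_I(x)|_v .
$$
By (\ref{eqn:product}) its average over $\tau$ is $\eta(x)$. By (\ref{eqn:range}), each unit
point $x$ therefore admits a $\tau$ such that
\begin{equation}\label{eqn:good}
\gamma_\tau(x)\geq\frac{\eta(x)}2+\frac{e_\tau(x)}{16n}.
\end{equation}
For each $v$ choose a basis $I_v\subset\tau J$ which maximizes
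$|\det L_{I_v}|_v/\prod_{i\in I_v}|L_i(x)|_v$. For $v\notin S$ the denominator is $1$, so we
may make a choice which depends only on the set $\tau J$. There are at most $d^{2n-1}$ such
sets, and at most $4^n$ unordered choices at each $v\in S$. Hence at most $d^{2n-1}4^{ns}$
families $(I_v)_v$ occur.

For the family attached to $x$, and $T=S$, we have $\gamma(x)=\gamma_\tau(x)$ and
$e(x)\leq e_\tau(x)$. So $\gamma(x)\geq\delta e(x)$ with $\delta=1/(16n)$. If
$\gamma(x)<2n\log n$, Lemma \ref{lem:box}(b) applies. Otherwise, outside the two subspaces of
Lemma \ref{lem:system}, (\ref{eqn:good}) gives $h(\cL)\leq R\gamma(x)$ with $R=Cn^4d$, and
Lemma \ref{lem:box}(a) applies. The total number of subspaces is at most
$$
2+d^{2n-1}4^{ns}(2n)^{Cns}(\log3R)^2\leq d^{2n}(2n)^{Cns}.
$$
This proves Proposition \ref{pro:A}, and with it Lemma \ref{lem:full}.

\section{Logarithmic vectors}\label{sec:Objects}

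From now on we assume the hypotheses of Proposition \ref{pro:B}. The positive constants $c$,
$C$, $C_1$, $C_2$ depend only on $m$, and $\theta_0$ is chosen small in terms of them.

\subsection{Notation}
We may assume that $Y$ contains a unit point. Let $V\subset K^m$ be the smallest subspace with
$Y\subset\bP(V)$, and let $n=\dim V$. Then $2\leq n\leq m$. We restrict the system to $V$. A
proper subspace of $V$ lies in a hyperplane that does not contain $Y$, so such subspaces may be
used in the covering. By Lemma \ref{lem:full}, there are finitely many unit points up to scalars.

A proper subspace of the dual of $V\otimes E$ contains at most $b$ of the forms. So the set $\cI$
of ordered bases has at least $(d-b)^n\geq d^n/2$ elements. Since $\prod_{I\in\cI}\det L_I$ lies
in $K^*$,
\begin{equation}\label{eqn:avgdet}
\sum_{I\in\cI}\sum_v\log|\det L_I|_v=0 .
\end{equation}

For a unit point $x$ define
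$$
\bar u_v(x)=\avg_iu_{v,i}(x),\qquad \lam_{v,i}(x)=u_{v,i}(x)-\bar u_v(x),
$$
$$
\sigma_v(x)=-\min_i\lam_{v,i}(x),\qquad \sigma(x)=\sum_v\sigma_v(x).
$$
We have $\sum_v\bar u_v(x)=0$, because $\prod_iL_i(x)\in K^*$. The vector
$\lam(x)\in\bR^{S\times d}$ depends only on the line through $x$, and $\sum_i\lam_{v,i}(x)=0$ for
each $v$. We use the norm
$$
\|z\|=\sum_{v\in S}\avg_i|z_{v,i}|
$$
on $\bR^{S\times d}$. The distance $\|\lam(x)-\lam(x')\|$ does not depend on the normalization.

\subsection{The radius}\label{sec:radius}
\begin{lemma}\label{lem:small}
There are $c>0$ and an integer $M_0\leq d^{\,C}$ such that the unit points within distance $c$ of
any given unit point lie in at most $M_0$ proper subspaces of $V$.
\end{lemma}
\begin{proof}
Normalize at the given point. Call $(i_0,\ldots,i_n)$ good if $(i_1,\ldots,i_n)$ is a basis and
$L_{i_0}$ is proportional to none of its forms. At least half of all tuples are good. By
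(\ref{eqn:product}), the average of $h(L_{i_0}(x):\cdots:L_{i_n}(x))$ over all tuples is at most
$(n+1)\|\lam(x)\|$. So if $\|\lam(x)\|\leq c$, this height is at most $2(n+1)c$ for some good tuple.

Fix a good tuple. After reordering, $L_{i_0}=a_1L_{i_1}+\cdots+a_lL_{i_l}$ with $2\leq l\leq n$ and
all $a_j\neq0$. The numbers $y_j=L_{i_j}(x)/L_{i_0}(x)$ satisfy $\sum a_jy_j=1$. A vanishing subsum
puts $x$ in one of at most $2^n$ proper subspaces. Otherwise, for small $c$, Theorem \ref{thm:BZ}
leaves at most $C$ values for $y_1$, and $x$ lies in the proper subspace $L_{i_1}=y_1L_{i_0}$.
\end{proof}

If all unit points lie in $M_0$ proper subspaces, Proposition \ref{pro:B} holds. Otherwise let $r$ be
the least number such that, for some unit point $x_1$, the unit points within distance $r$ of $x_1$
do not lie in $M_0$ proper subspaces. Then $r>c$, so any constant is at most $Cr$.

Normalize at $x_1$, so that $\lam(x_1)=0$. Choose a basis $x_1,\ldots,x_n$ of $V$ consisting of unit
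points with $\|\lam(x_j)\|\leq r$. By (\ref{eqn:hL}),
\begin{equation}\label{eqn:hLr}
h(\cL)\leq ndr+\log n!\leq Cdr .
\end{equation}

\subsection{A common majorant}
\begin{lemma}\label{lem:majorant}
Let $2\theta\leq\delta\leq1/2$. There is a nonnegative $g\in\bR^{S\times d}$, and for each unit point
$x$ a nonnegative $\rho(x)\in\bR^{S\times d}$, such that
$$
|\lam_{v,i}(x)|\leq g_{v,i}+\rho_{v,i}(x),\qquad \|g\|\leq C\delta^{-n}r,\qquad
\|\rho(x)\|\leq3\delta\sigma(x).
$$
\end{lemma}
\begin{proof}
For every place $v$ and every $I\in\cI$, put
\begin{align*}
\alpha_{v,i}&=\max_j\lam_{v,i}(x_j)+\eps_v\log n,\\
\beta_{v,I}&=\sum_{i\in I}\alpha_{v,i}+\sum_j\bar u_v(x_j)-\log\bigl|\det(L_i(x_j))_{i\in I,\,j}\bigr|_v .
\end{align*}
Then $\alpha_{v,i}\geq\eps_v\log n$ and $\|\alpha\|\leq Cr$. Expanding the determinant shows that
$\beta_{v,I}\geq0$. Put $\beta_v=d^{-n}\sum_{I\in\cI}\beta_{v,I}$. By (\ref{eqn:avgdet}) and the
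product formula in $K$, we have $\sum_v\beta_v\leq n\|\alpha\|\leq Cr$.

Fix $v\in S$ and a unit point $x=\sum\xi_jx_j$. Let
$$
\nu=\max_j\bigl(\log|\xi_j|_v+\bar u_v(x_j)\bigr)-\bar u_v(x).
$$
The triangle inequality and Cramer's rule give, respectively,
\begin{equation}\label{eqn:nu}
\lam_{v,i}(x)\leq\nu+\alpha_{v,i},\qquad
\nu\leq\max_{i\in I}\lam_{v,i}(x)+\beta_{v,I}\quad(I\in\cI).
\end{equation}
Put $y_v=(2/\delta)^n\beta_v$ and $P=\{i:\lam_{v,i}(x)<\nu-y_v\}$. If $|P|\geq\delta d$, then $P^n$
contains at least $(\delta d-b)^n\geq(\delta d/2)^n$ bases. Each of them has $\beta_{v,I}>y_v$ by
(\ref{eqn:nu}), which contradicts the definition of $\beta_v$. So $|P|<\delta d$.

Let $\bar\alpha_v=\avg_i\alpha_{v,i}$. The $\lam_{v,i}(x)$ have average zero. They are at most
$\nu+\alpha_{v,i}$, at least $\nu-y_v$ off $P$, and at least $-\sigma_v(x)$ on $P$. Therefore
$$
-\bar\alpha_v\leq\nu\leq y_v+2\delta\sigma_v(x).
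$$
It follows that $|\lam_{v,i}(x)|\leq y_v+\alpha_{v,i}+\bar\alpha_v+2\delta\sigma_v(x)$ off $P$, and
$|\lam_{v,i}(x)|\leq\sigma_v(x)$ on $P$. Take $g_{v,i}=y_v+\alpha_{v,i}+\bar\alpha_v$, and let
$\rho_{v,i}(x)$ be $2\delta\sigma_v(x)$ off $P$ and $\sigma_v(x)$ on $P$.
\end{proof}

\subsection{Sign patterns}
\begin{lemma}\label{lem:signs}
Fix $v\in S$ and real numbers $\mu_1,\ldots,\mu_d$. As $x$ runs over the unit points, the set
$\{i:\lam_{v,i}(x)>\mu_i\}$ takes at most $(d+1)^{n^2+1}$ values.
\end{lemma}
\begin{proof}
The set is $\{i:|L_i(x)|_v>y\exp(\mu_i)\}$ for some $y>0$. If $v$ is infinite, raise the inequality to
the power $2/\eps_v$. It becomes linear in $y^{2/\eps_v}$ and in the $n^2$ real coordinates of the
Hermitian matrix $x\bar x^{\,t}$. Open half-spaces through the origin in $\bR^{n^2+1}$ have
Vapnik--Chervonenkis dimension $n^2+1$, so the bound follows from Sauer's lemma \cite{Sau}.

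If $v$ is finite, we use the ultrametric form of Carath\'eodory's theorem (compare \cite{Che-Men}). Let
$Z$ be the complement of the set. Among the subsets $B\subset Z$ that index a basis of the span of
$(L_i)_{i\in Z}$, choose one which maximizes $|\det L_B|_v\prod_{j\in B}\exp(-\mu_j)$, the determinant
being taken in that span. Then $i\in Z$ if and only if $L_i=\sum_{j\in B}a_jL_j$ with
$|a_j|_v\leq\exp(\mu_i-\mu_j)$ for all $j$. One direction follows from maximality and Cramer's rule, and
the other from the ultrametric inequality. So $Z$ is determined by $B$, which has at most $n$ elements.
\end{proof}

\section{Proof of Proposition \ref{pro:B}}\label{sec:ProofB}

Put $A=\theta^{-\kappa}$. Then $A\leq d$, and $A$ is as large as we wish. Call a unit point \emph{deep} if
$\sigma(x)>A^{n+1}r$, and \emph{shallow} otherwise. We will twice use the estimate
\begin{equation}\label{eqn:binom}
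\binom st\leq(3s/t)^t\leq(3d)^t\qquad\text{for }s/A\leq t\leq s .
\end{equation}

\subsection{Contribution from deep points}
\begin{lemma}\label{lem:deep}
The deep points lie in at most $d^{\,C(1+s/A)}$ proper subspaces of $V$.
\end{lemma}
\begin{proof}
Let $x$ be deep, and write $\sigma=\sigma(x)$. Lemma \ref{lem:majorant} with $\delta=1/A$ gives
$\|\lam(x)\|\leq CA^nr+3\sigma/A\leq C\sigma/A$. Also $c<r\leq\sigma/A$.

For $I\in\cI$ put $w_I=\sum_v\max_{i\in I}|\lam_{v,i}(x)|$. Its average over $\cI$ is at most
$2n\|\lam(x)\|$. By (\ref{eqn:avgdet}) there is therefore an $I$ such that
\begin{equation}\label{eqn:I}
\sum_v\log|\det L_I|_v\geq(n+2)w_I-C\sigma/A .
\end{equation}
Let $t=\lceil C_1s/A\rceil$, where $C_1\geq1$ is fixed below. Since $A$ is large, $t\leq s$. Let $T$ consist
of $t$ places of $S$ with the largest values of $\sigma_v(x)$. Then
$$
\sigma_T:=\sum_{v\in T}\sigma_v(x)\geq C_1\sigma/A .
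$$

For $v\in T$ choose $i_v$ with $\lam_{v,i_v}(x)=-\sigma_v(x)$, and write $L_{i_v}=\sum_{j\in I}a_jL_j$.
Evaluating at $x_1$ gives $\sum a_j=1$. So the largest $|a_j|_v$ is at least $n^{-\eps_v}$. Let $I_v$ be
obtained from $I$ by replacing a corresponding index $j$ by $i_v$. Then
$|\det L_{I_v}|_v\geq n^{-\eps_v}|\det L_I|_v$. For $v\notin T$ put $I_v=I$.

Since $\sum_v\bar u_v(x)=0$, we may replace $u$ by $\lam$ in the definition of $\gamma(x)$. By (\ref{eqn:I}),
$$
\gamma(x)\geq\sum_v\log|\det L_I|_v-\log n-nw_I+\sigma_T\geq2w_I+\sigma_T-C\sigma/A,
$$
where $C$ does not depend on $C_1$. Choose $C_1$ so large that
$$
\gamma(x)\geq2w_I+\sigma_T/2,\qquad \sigma_T/2\geq\max\{r,2n\log n\}.
$$
We also have $e(x)\leq2w_I+\sigma_T\leq2\gamma(x)$. By (\ref{eqn:hLr}), Lemma \ref{lem:box}(a) applies with
$\delta=1/2$ and $R=Cd$. It gives at most $d^{\,C(t+1)}$ subspaces for each choice of $I$, $T$ and
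$(i_v)_{v\in T}$. There are at most $d^n\binom std^t$ such choices, and we conclude by (\ref{eqn:binom}).
\end{proof}

\subsection{Interpolation sets}
Let $\mathcal R_j$ be the part of degree $j$ of the homogeneous coordinate ring of $Y$, tensored with $E$, and
let $N_j=\dim\mathcal R_j$. Put
$$
k=\lceil bA^{n+2}\rceil,\qquad D=d-b+k,\qquad N=N_D .
$$
For small $\theta_0$ we have $k\leq d$, so $D\leq2d$. We need two facts about these spaces.

First, $\mathcal R_j$ is spanned by products of $j$ forms $L_i$ with distinct indices when $j\leq d-b$. This
follows by induction on $j$: a product of fewer than $d-b$ forms omits at least $b+1$ of them, and those span
all linear forms.

Second, we have Macaulay's inequality $(j+1)N_{j+1}\leq(j+n)N_j$. To see it, take the standard monomials for a
monomial order in coordinates $X_1,\ldots,X_n$ on $V$. They are closed under division. Count the pairs
$(X^a,l)$ with $X^a$ standard of degree $j$, giving each the weight $a_l+1$. The total is $(j+n)N_j$, and the
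pairs for which $X^aX_l$ is standard contribute $(j+1)N_{j+1}$. Applying the inequality $k$ times gives
\begin{equation}\label{eqn:growth}
N':=N-N_{d-b}\leq\frac{nk}{d-b}\,N\leq C\theta A^{n+2}N .
\end{equation}

An \emph{interpolation set} is a list $X=(z_1,\ldots,z_N)$ of shallow unit points on $Y$ for which evaluation
$\mathcal R_D\to E^N$ is bijective. A set of shallow points on $Y$ which contains no interpolation set lies on a
hypersurface of degree $D$ over $K$ that does not contain $Y$. Put $\lam(X)=\avg_j\lam(z_j)$.

\begin{proposition}[equidistribution]\label{pro:equi}
There is $C_2\geq1$ such that any two interpolation sets satisfy
$$
\|\lam(X)-\lam(X')\|\leq C_2\,r/A .
$$
\end{proposition}
\begin{proof}
Choose a basis $\cB$ of $\mathcal R_{d-b}$ made of products of forms with distinct indices. Multiplication by
$L_i^k$ is injective on $\mathcal R_{d-b}$. Indeed, if $L_i^kP=0$, then $P$ vanishes on $X$. So $\ell^kP=0$ in
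$\mathcal R_D$ for a nonzero linear form $\ell$ on $V$ over $K$, and $\ell$ is not a zero divisor.

For each index $i$ and each $I\in\cI$, complete $L_i^k\cB$ to a basis of $\mathcal R_D$ by adding $N'$ elements,
each of which is a member of $\cB$ times a monomial of degree $k$ in the $L_a$, $a\in I$. Let $\Delta_{i,I}(X)$ be
the determinant of the values of this basis on $X$. The quotient
\begin{equation}\label{eqn:quotient}
q=\Delta_{i,I}(X)/\Delta_{i,I}(X')
\end{equation}
does not depend on the basis. In particular it is independent of $i$ and $I$, and it lies in $K^*$.

We now estimate the local contributions. Define
$$
f_{v,\tau}^{i,I}(X)=\log|\tau\Delta_{i,I}(X)|_v-D\sum_j\bar u_v(z_j)-k\sum_j\lam_{v,\tau i}(z_j).
$$
By (\ref{eqn:product}), $\sum_v\avg_\tau f^{i,I}_{v,\tau}(X)=0$. A conjugate of a member of $\cB$ omits exactly $b$
forms, and $\sum_a\lam_{v,a}(z_j)=0$. So the logarithm of its absolute value at $z_j$ is at most
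$(d-b)\bar u_v(z_j)+b\sigma_v(z_j)$.

Apply Lemma \ref{lem:majorant} with $\delta=A^{-n-2}$. In each term of the determinant, exactly $N'$ of the points
$z_j$ are matched with added elements. For such a point the monomial of degree $k$ exceeds the contribution
$k\,u_{v,\tau i}(z_j)$ by at most $k\sum_a|\lam_{v,\tau a}(z_j)|$, where $a$ runs over the $n+1$ entries of $(i,I)$.
Hence $f^{i,I}_{v,\tau}(X)\leq0$ for $v\notin S$, and for $v\in S$
$$
f^{i,I}_{v,\tau}(X)\leq\eps_vN\log N+b\sum_j\sigma_v(z_j)
+k\sum_a\Bigl(N'g_{v,\tau a}+\sum_j\rho_{v,\tau a}(z_j)\Bigr).
$$
The right side is nonnegative, and a function with total sum zero has absolute sum equal to twice the sum of its
positive part. Average over $i$ and $I$, using $|\cI|\geq d^n/2$, the bound $\sigma(z_j)\leq A^{n+1}r$, and
(\ref{eqn:growth}). We get
$$
\frac1{kN}\avg_{i,I}\sum_v\avg_\tau\bigl|f^{i,I}_{v,\tau}(X)\bigr|
\leq C\Bigl(\frac{\log N}k+\frac{bA^{n+1}r}k+\theta A^{(n+1)(n+2)}r+\frac rA\Bigr).
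$$
Each term on the right is at most $Cr/A$. For the first, $\log N\leq C\log d$ and $k/A\geq bA\geq d^\kappa$. For the
second, use the definition of $k$. For the third, $\theta=A^{-(m+2)^2}$ and $(n+1)(n+2)<(m+2)^2$. The same estimate
holds for $X'$.

By (\ref{eqn:quotient}), there are real numbers $\zeta_v$, independent of $i$, $I$ and $\tau$, such that
$$
\frac{f^{i,I}_{v,\tau}(X')-f^{i,I}_{v,\tau}(X)}{kN}=\lam_{v,\tau i}(X)-\lam_{v,\tau i}(X')-\zeta_v .
$$
Therefore $\sum_{v\in S}\avg_i|\lam_{v,i}(X)-\lam_{v,i}(X')-\zeta_v|\leq Cr/A$. Since
$\lam_{v,i}(X)-\lam_{v,i}(X')$ has average zero in $i$, this also gives $\sum_{v\in S}|\zeta_v|\leq Cr/A$. The
proposition follows.
\end{proof}

\subsection{Contribution from shallow points}
If there is no interpolation set, the shallow points on $Y$ lie on one hypersurface of the required kind. Otherwise
fix an interpolation set $X_0$ and put $\mu=\lam(X_0)$.

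The unit points with $\|\lam(x)-\mu\|<r/2$ are finite in number up to scalars, and their mutual distances are less
than $r$. By the minimality of $r$ in Section \ref{sec:radius}, they lie in at most $M_0$ proper subspaces of $V$.

Now let $x$ be a shallow point on $Y$ with $\|\lam(x)-\mu\|\geq r/2$. Put $t=\lfloor4C_2s/A\rfloor+1$. Since $A$ is
large, $t\leq s$. Let $T$ consist of $t$ places of $S$ with the largest values of $\avg_i|\lam_{v,i}(x)-\mu_{v,i}|$.
For $v\in T$ put $P_v=\{i:\lam_{v,i}(x)>\mu_{v,i}\}$, and define the linear function
$$
\phi(z)=\frac1d\sum_{v\in T}\sum_{i\in P_v}z_{v,i}
$$
on $\bR^{S\times d}$. Then $\phi(z)\leq\|z\|$ for all $z$. The entries of $\lam(x)-\mu$ at each place have sum zero, so
$$
\phi(\lam(x)-\mu)\geq\frac t{2s}\,\|\lam(x)-\mu\|\geq\frac{tr}{4s}>\frac{C_2r}A .
$$
By Lemma \ref{lem:signs} and (\ref{eqn:binom}), at most $d^{\,Ct}$ functions $\phi$ arise in this way.

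Fix one of them, and consider all shallow points $x$ on $Y$ with $\phi(\lam(x)-\mu)>C_2r/A$. An interpolation set $X$
among them would satisfy $\|\lam(X)-\mu\|\geq\phi(\lam(X)-\mu)>C_2r/A$, which Proposition \ref{pro:equi} forbids. So
these points lie on one hypersurface of degree $D\leq2d$ over $K$ that does not contain $Y$.

Adding the subspaces of Lemma \ref{lem:deep}, we have covered the unit points on $Y$ by at most
$$
d^{\,C(1+s/A)}+M_0+d^{\,Ct}\leq d^{\,C(1+s\theta^\kappa)}
$$
hypersurfaces of the required kind. This proves Proposition \ref{pro:B}.

\end{document}
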